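\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{introthm}{Theorem}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\ep}{\epsilon}
\newcommand{\dd}{\mathrm d}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\sh}{\mathbin{\sqcup\!\sqcup}}

\begin{document}

\title{Quintuple Hodge integrals and twisted supergravity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We evaluate, in every genus, the integral over the moduli space of stable curves of a product of five Hodge polynomials whose parameters sum to zero. The answer is a Bernoulli multiple of a Laurent coefficient of the index of eleven-dimensional supergravity. This proves the conjecture of Giacchetto, Pandharipande, and Schuler on constant maps to Calabi--Yau fivefolds. The argument uses two tests: first-order behavior along the divisor corresponding to the non-minimal twist that Raghavendran, Saberi, and Williams study in supergravity, and invariance under the conifold flop. We show that these tests characterize the index, and that the Hodge integrals pass both.
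\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

Hodge integrals are the building blocks of Gromov--Witten theory in the presence of a torus action. Those with three Hodge factors are well understood when the three parameters sum to zero. Faber and Pandharipande evaluated the unpointed ones \cite{FP}, and the pointed ones are given by the Mari\~no--Vafa formula \cite{LLZ,OP}. Much of the theory of toric Calabi--Yau threefolds rests on these two results.

M-theory predicts a parallel story with five factors. Nekrasov computed the index of eleven-dimensional supergravity on $\CC^5$ \cite{Nek}, and Nekrasov and Okounkov placed it in a conjectural theory of membranes on Calabi--Yau fivefolds \cite{NO}. Brini and Schuler proposed that this theory is computed by equivariant stable maps to the fivefold \cite{BS}. Giacchetto, Pandharipande, and Schuler then conjectured that the constant maps reproduce the supergravity index \cite[Conjecture 1.2]{GPS}. They showed \cite[Theorem 1.4]{GPS} that their conjecture is equivalent to a closed formula for the integrals
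\[
H_g(\ep_1,\dots,\ep_5)=\int_{\Mb_g}\prod_{i=1}^5\frac{\ep_i^g-\lambda_1\ep_i^{g-1}+\dots+(-1)^g\lambda_g}{\ep_i},\qquad \ep_1+\dots+\ep_5=0.
\]

In this paper we prove the conjecture. We normalize the index as
\[
I(\ep)=\frac{\sum_{i=1}^5 2\sinh \ep_i}{\prod_{i=1}^5 2\sinh(\ep_i/2)},
\]
and write $I_g$ for its homogeneous part of degree $2g-2$. Let $B_{2k}$ be the Bernoulli numbers and put $\beta_k=B_{2k}/(2k)!$.

\begin{introthm}\label{thm:main}
For every $g\ge2$ and $\ep_1+\dots+\ep_5=0$,
\[
H_g=\frac{B_{2g-2}}{4g-4}\,I_g
=\frac{B_{2g-2}}{4g-4}\sum_{i<j}\sum_{k=0}^g\beta_k\beta_{g-k}\,\ep_i^{2k-1}\ep_j^{2g-2k-1}.
\]
\end{introthm}

The constant $r_g=B_{2g-2}/(4g-4)$ equals $-\frac12\zeta(3-2g)$. Thus $H_g$ is the degree $2g-2$ part of the zeta-regularized plethystic sum $-\frac12\sum_{k\geq1} I(k\ep)/k$. For example, $H_2=(e_2-e_3e_4/e_5)/5760$ in terms of elementary symmetric functions. As explained in \cite{GPS}, a formula of this kind globalizes by Riemann--Roch.

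\begin{introcor}\label{cor:global}
Let $Z$ be a smooth quasi-projective fivefold with a torus action that preserves a holomorphic volume form and has proper fixed locus. For $g\ge2$, the equivariant Gromov--Witten invariant of $Z$ in genus $g$ and degree zero is $r_g$ times the degree $2g-2$ part of the character $\chi(Z,\mathrm T_Z)-\chi(Z,\Omega^1_Z)$.
\end{introcor}

\subsection*{The role of twisted supergravity}

Raghavendran, Saberi, and Williams model the minimal twist of supergravity by a theory of vector fields and one-forms on a Calabi--Yau fivefold \cite{RSW}. Its symmetry algebra on flat space is a central extension of $E(5,10)$, whose supercharacter is $I$. They probe this model by making it collapse onto a theory holomorphic in two variables, either by deforming it by a two-form of rank two (the non-minimal twist), or by placing it on the product of $\CC^2$ with a Calabi--Yau threefold.

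That paper does not concern moduli of curves, and it uses these constructions as consistency checks. The first corresponds to a specialization of the weights that we use for Hodge integrals, and the second resembles the setting of our flop argument.
\begin{itemize}
\item In \S\ref{s:index} we record how $I$ behaves under both. The non-minimal twist restricts it to the divisor $\ep_4+\ep_5=0$. On the product of $\CC^2$ with the resolved conifold, the index is unchanged by the flop.
\item In \S\ref{s:nonmin} we show that $H_g-r_gI_g$ vanishes on the non-minimal divisor together with its first derivatives.
\item In \S\ref{s:graphs} and \S\ref{s:conifold} we show that $H_g$ is also unchanged by the flop.
\item In \S\ref{s:rigid} we show that these two properties force $H_g=r_gI_g$.
\end{itemize}
No physical conjecture is assumed.

\subsection*{Relationship to earlier work}

On a divisor $\ep_i+\ep_j=0$, two Hodge factors cancel and Theorem \ref{thm:main} reduces to \cite{FP}. Any single genus can be checked by a finite computation. In positive degree, closed formulas have been proved for special torus actions \cite{BS,Sch,HS}; see also \cite{DS} for recent work on local flops. Theorem \ref{thm:main} allows all genera and the full Calabi--Yau torus at once.

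Our proof of flop invariance passes through a conifold gap of the refined kind predicted by Huang and Klemm \cite{HK}. Unrefined gap theorems have been proved by Brini \cite{Bri} and, using topological recursion, by Chen, Chen, Fang, and Zong \cite{CCFZ}. Our main input at this step is a formula of Alexandrov, Bychkov, Dunin-Barkowski, Kazarian, and Shadrin \cite{ABDKS}, which grew out of work of Hock. The use of flops to pin down a characteristic class goes back to Totaro \cite{Tot}.

\section{The supergravity index}\label{s:index}

In this section we collect the properties of $I$ that we will later establish for the Hodge integrals. Throughout, $V\subset\CC^5$ denotes the hyperplane $\sum\ep_i=0$.

\subsection{The local character}

By \cite[\S2]{RSW}, the symmetry algebra of twisted supergravity on flat space is the cohomology of the sum of two complexes,
\[
\operatorname{Vect}(\CC^5)\xrightarrow{\ \operatorname{div}\ }\mathcal O(\CC^5),\qquad \mathcal O(\CC^5)\xrightarrow{\ \partial\ }\Omega^1(\CC^5),
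\]
whose first terms are even. The two copies of $\mathcal O$ cancel in the supercharacter. With tangent weights $q_i=e^{\ep_i}$, what remains is $\sum(q_i-q_i^{-1})/\prod(1-q_i^{-1})=I$.

Set
\[
\phi(x)=\tfrac12\coth(x/2)=\sum_{k\ge0}\beta_kx^{2k-1}.
\]
The addition formula reads
\begin{equation}\label{eq:add}
\phi(x)\phi(y)+\phi(y)\phi(z)+\phi(z)\phi(x)=-\tfrac14\qquad (x+y+z=0).
\end{equation}

\begin{lem}\label{lem:index}
On $V$ we have $I=\frac12+\sum_{i<j}\phi(\ep_i)\phi(\ep_j)$.
\end{lem}

\begin{proof}
Put $C_i=(q_i+1)/(q_i-1)=2\phi(\ep_i)$. Since $\prod q_i=1$,
\[
32I=\sum_i(C_i+1)\prod_{j\ne i}(C_j-1)-\sum_i(C_i-1)\prod_{j\ne i}(C_j+1)=10+2e_2(C)-6e_4(C).
\]
The same condition gives $\prod(C_i+1)=\prod(C_i-1)$, that is, $1+e_2(C)+e_4(C)=0$.
\end{proof}

This gives the second equality in Theorem \ref{thm:main}. It also gives
\begin{equation}\label{eq:Inm}
I(\ep_1,\ep_2,\ep_3,x,-x)=\phi'(x)=\frac1{(1-e^x)(1-e^{-x})}.
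\end{equation}
This is the character of $\mathcal O(\CC^2)$, the symmetry algebra of the non-minimal twist \cite[\S4]{RSW}.

\subsection{Flops}

Let $X$ be the total space of $\mathcal O(-1)^{\oplus2}\to\PP^1$, and let $Z=X\times\CC^2$. We parametrize the Calabi--Yau torus of $Z$ by $p,a,b,c,d$ with $a+b+c+d=0$, so that the tangent weights at the two fixed points are
\begin{equation}\label{eq:weights}
\mathbf w_1=(a-p,\,p,\,b,\,c,\,d),\qquad \mathbf w_2=(p-a,\,a,\,a+b-p,\,c,\,d).
\end{equation}
Flopping $X$ exchanges $a$ and $b$. We therefore call a symmetric function $D$ on $V$ \emph{flop invariant} if
\begin{equation}\label{eq:flop}
D(\mathbf w_1)+D(\mathbf w_2)\quad\text{is symmetric under } a\leftrightarrow b.
\end{equation}

\begin{lem}\label{lem:Iflop}
The function $I$, and hence each $I_g$, is flop invariant.
\end{lem}

\begin{proof}
Apply \eqref{eq:add} to the triples $(a-p,p,-a)$ and $(a-p,b,p-a-b)$. With $A=\phi(a)+\phi(b)$, $C=\phi(c)+\phi(d)$, and $P=\phi(p)+\phi(a+b-p)$, Lemma \ref{lem:index} then gives
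\[
I(\mathbf w_1)+I(\mathbf w_2)=\tfrac12+2\phi(c)\phi(d)+AC+CP+PA.\qedhere
\]
\end{proof}

\section{The non-minimal twist}\label{s:nonmin}

We now compare the two sides of Theorem \ref{thm:main} near the non-minimal divisor. Our goal is the following statement.

\begin{prop}\label{prop:first}
For $g\geq 2$, the function $H_g-r_gI_g$ on $V$ vanishes to order at least two along each divisor $\ep_i+\ep_j=0$.
\end{prop}

\subsection{Hodge classes}

Mumford's formula \cite{Mum} says that the even Chern characters of the Hodge bundle on $\Mb_{g,n}$ vanish in positive degree, and that
\begin{equation}\label{eq:mumford}
\ch_{2k-1}=\beta_k\Big(\kappa_{2k-1}-\sum_{i=1}^n\psi_i^{2k-1}+\frac12\iota_*\sum_{i+j=2k-2}(-1)^i\psi^i\psi'^j\Big).
\end{equation}
Here $\iota$ is the sum of the boundary gluing maps, with the branches of the node ordered. We use the normalized classes
\begin{equation}\label{eq:L}
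L(w)=\sum_i(-1)^i\lambda_iw^{-i}=\exp\Big(-\sum_{k\ge1}(2k-2)!\,\ch_{2k-1}w^{1-2k}\Big).
\end{equation}
They satisfy $L(w)L(-w)=1$, restrict multiplicatively to boundary strata, and are compatible with forgetting points. In these terms,
\[
H_g=(\ep_1\cdots\ep_5)^{g-1}\int_{\Mb_g}\prod_iL(\ep_i).
\]

\subsection{Triple Hodge integrals at opposite points}

Take $(\ep_1,\ep_2,\ep_3)=(1,\tau,-\tau')$, where $\tau$ is generic and $\tau'=\tau+1$. Put $e=\ep_1\ep_2\ep_3$ and $\mathbb L=L(\ep_1)L(\ep_2)L(\ep_3)$. Define power series in $u$ by
\begin{align*}
P_1(w)&=1+\sum_{g\ge1}(-u^2e)^g\int_{\Mb_{g,1}}\frac{w^2\,\mathbb L}{1-w\psi_1},\\
P_2(w_1,w_2)&=\sum_{g\ge1}(-u^2e)^g\int_{\Mb_{g,2}}\frac{\mathbb L}{(1-w_1\psi_1)(1-w_2\psi_2)}.
\end{align*}
Their coefficients are polynomials in $w$, respectively in $w_1,w_2$.

We write $[x]=2\sinh(ux/2)$ and $\ell(x)=\log([x]/ux)$. By the Euler--Maclaurin formula, the odd series
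\begin{equation}\label{eq:theta}
\theta(x)=\sum_{g\ge2}2r_g\,u^{2g-2}\sum_{k=1}^g\beta_{g-k}\frac{x^{2k-1}}{(2k-1)!}
\end{equation}
satisfies
\begin{equation}\label{eq:trap}
\theta(x+1)-\theta(x)=\tfrac12\big(\ell(x)+\ell(x+1)\big).
\end{equation}
Let $\Theta(w)=\sum_{i=1}^3\theta(\ep_iw)$.

\begin{lem}\label{lem:opposite}
We have
\[
\log P_1(w)=-\Theta(w)-\frac12\sum_{i=1}^3\ell(\ep_iw),\qquad
wP_2(w,-w)=(u\partial_u-w\partial_w)\Theta(w).
\]
\end{lem}

\begin{proof}
For positive integers $m_i$, the Mari\~no--Vafa formula \cite{LLZ,OP} states that
\begin{multline*}
u^{n-2}(\tau\tau')^{n-1}\prod_{i=1}^n\frac{m_i\prod_{j=1}^{m_i-1}(\tau m_i+j)}{(m_i-1)!}\sum_{g\ge0}(-u^2e)^g\int_{\Mb_{g,n}}\frac{\mathbb L}{\prod_i(1-m_i\psi_i)}\\
=\big\langle\alpha_{m_1}\cdots\alpha_{m_n}\,U\big\rangle^{\circ},\qquad
U=\exp(u\tau\mathcal F_2)\exp\Big(\sum_{k\ge1}\frac{\alpha_{-k}}{k[k]}\Big).
\end{multline*}
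The unstable integrals are $m_1^{-2}$ and $(m_1+m_2)^{-1}$. The right side is a connected vacuum expectation on the infinite wedge, and $\mathcal F_2$ acts on a partition by the sum of its contents.

We evaluate it with the operators $\mathcal E_k(z)$ of \cite{OP,OP2}. For $k\neq0$ they satisfy $\alpha_k=\mathcal E_k(0)$, and for $k>0$ they kill the vacuum. Moreover $\mathcal E_0(ux)$ acts on the vacuum by $1/[x]$, and
\[
\big[\mathcal E_j(ux),\mathcal E_k(uy)\big]=[jy-kx]\,\mathcal E_{j+k}(ux+uy),\qquad
\exp(-z\mathcal F_2)\,\alpha_m\exp(z\mathcal F_2)=\mathcal E_m(zm).
\]
These relations and the $q$-binomial theorem give
\[
U^{-1}\alpha_mU=\sum_{l\ge0}\Big(\prod_{j=0}^{l-1}\frac{[\tau m+j]}{[j+1]}\Big)\mathcal E_{m-l}(u\tau m).
\]
For $n=1$ we obtain $\log P_1(m)=\sum_{j=1}^{m-1}\ell(\tau m+j)-\sum_{j=1}^m\ell(j)$. The first formula follows from \eqref{eq:trap} and polynomiality.

For $n=2$ we obtain
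\begin{multline}\label{eq:two}
\frac1{m+w}+P_2(m,w)=P_1(m)P_1(w)\frac{[\tau m][\tau w]}{u^2\tau\tau'm^2w^2}\\
\times\sum_{k=1}^m\frac{[k\tau(m+w)]}{[\tau(m+w)]}\prod_{j=1}^k\frac{[m-j+1]\,[\tau'w+j-1]}{[\tau'm-j]\,[w+j]}.
\end{multline}
Fix the positive integer $m$. Each coefficient in $u$ is rational in $w$, so \eqref{eq:two} holds identically in $w$. Put $w=-m+\delta$ and take the constant term in $\delta$. We use $\chi(x)=\partial_x\log[x]$, which satisfies
\[
\chi(x)-\chi(y)=\frac{u[y-x]}{[x][y]},\qquad x\chi(x)=1+u\partial_u\ell(x).
\]

At $\delta=0$ the factor before the sum is $-u[\tau m]/(m[m][\tau'm])$. Also $[k\tau\delta]/[\tau\delta]=k+O(\delta^2)$. For $k<m$ the product telescopes at $\delta=0$ to $[m][\tau'm]/([m-k][\tau'm-k])$. Writing $j=m-k$, these terms contribute
\[
-\sum_{j=1}^{m-1}\Big(1-\frac jm\Big)\big(\chi(j)-\chi(\tau m+j)\big).
\]
The term $k=m$ contains $1/[\delta]$, and it has residue $1$ by comparison with the left side. Its constant term is therefore the logarithmic derivative of its other factors at $w=-m$, namely
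\[
-\Theta'(m)+\frac{\chi(m)+\tau\chi(\tau m)+\tau'\chi(\tau'm)}2-\frac3{2m}-\tau\chi(\tau m)+\frac2m
-\tau'\sum_{j=1}^m\chi(\tau m+j)+\sum_{j=1}^{m-1}\chi(j).
\]
Adding the two contributions gives
\[
mP_2(m,-m)=-m\Theta'(m)+\sideset{}{''}\sum_{j=0}^m\big(j\chi(j)-(\tau m+j)\chi(\tau m+j)\big).
\]
Here the end terms have weight $\frac12$, and $x\chi(x)$ is $1$ at $x=0$. By \eqref{eq:trap}, the sum is $u\partial_u\big(\theta(m)+\theta(\tau m)-\theta(\tau'm)\big)=u\partial_u\Theta(m)$. Polynomiality in $m$ finishes the proof.
\end{proof}

\subsection{Matching to first order}

\begin{proof}[Proof of Proposition \ref{prop:first}]
Let $D=H_g-r_gI_g$. By symmetry and homogeneity, it is enough to work at the points $(\ep_1,\ep_2,\ep_3,x,-x)$ with $\ep_1,\ep_2,\ep_3$ as above. The constant map formula of \cite{FP} says that
\[
(-e)^{g-1}\int_{\Mb_g}\mathbb L=-\frac12\int_{\Mb_g}\lambda_{g-1}^3=r_g(2g-1)\beta_g .
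\]
Since $L(x)L(-x)=1$, we get $H_g=r_g(2g-1)\beta_gx^{2g-2}$ at these points. By \eqref{eq:Inm}, $D$ vanishes on the divisor.

Next put $J_k=(2k-1)!\,(-e)^{g-1}\int_{\Mb_g}\ch_{2k-1}\mathbb L$. By \eqref{eq:mumford},
\[
-2e\sum_{k\ge1}\frac{J_kw^{2k}}{(2k-1)!\,\beta_k}
\quad\text{is the coefficient of $u^{2g}$ in}\quad
\frac{P_1(w)P_1(-w)}{w^2}-u^2ew^2P_2(w,-w).
\]
Indeed, the terms of $P_1(w)P_1(-w)$ with a factor of genus zero give the $\kappa$ classes. Its other terms give the separating nodes, and $P_2$ gives the nonseparating node.

Let $p_j=\ep_1^j+\ep_2^j+\ep_3^j$, and let $N_g$ be the degree $2g-3$ part of $\prod_{i=1}^3(2\sinh(\ep_i/2))^{-1}$. Lemma \ref{lem:opposite} gives $P_1(w)P_1(-w)=eu^3w^3/\prod_i[\ep_iw]$. Together with the formula for $P_2$ and \eqref{eq:theta}, this yields $J_k=0$ for $k>g$, and
\begin{equation}\label{eq:J}
J_k=r_g\big((2g-2k-1)\beta_k\beta_{g-k}\,p_{2k-1}-\delta_{k,g-1}N_g\big),\qquad 1\le k\le g.
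\end{equation}

The vector field $\nu=\frac12(\partial_4+\partial_5)-\partial_1$ is tangent to $V$ and transverse to the divisor. By \eqref{eq:L}, on the divisor $\nu H_g$ is the sum of $\sum_kJ_kx^{2g-2k-2}$ and a term of degree $2g-2$ in $x$. By Lemma \ref{lem:index},
\[
\nu I=\phi'(x)\sum_{i=1}^3\phi(\ep_i)-\phi'(\ep_1)\big(\phi(\ep_2)+\phi(\ep_3)\big)
=\phi'(x)\sum_{i=1}^3\phi(\ep_i)-\prod_{i=1}^3\frac1{2\sinh(\ep_i/2)}.
\]
Comparing the degree $2g-3$ part with \eqref{eq:J}, we find that $\nu D=A\,x^{2g-2}$, with $A$ independent of $x$. Now take $x=-\ep_1$. At this point $D$ is regular, and it vanishes on the two distinct hyperplanes $\ep_4+\ep_5=0$ and $\ep_1+\ep_4=0$ through the point. Its differential is therefore zero there, so $A=0$.
\end{proof}

\section{Graph sums and a vanishing theorem}\label{s:graphs}

In this section we prove the vanishing result that will control the conifold singularity. The identities we need are rational in the weights, so we take all weights to be very general complex numbers.

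For a series $Y(\psi)=Y(0)\exp\sum_{m\ge1}t_m\psi^m$ with $Y(0)\neq0$, define a class on $\Mb_{g,n}$ by
\[
K[Y]=Y(0)^{-(2g-2+n)}\exp\Big(-\sum_{m\ge1}t_m\kappa_m\Big).
\]
Put $s=-c-d$. Let $\mathcal V_k\subset\CC[[\psi]]$ be the span of the series $(s-j\psi)^{-1}$ for $1\le j\le k$.

\begin{prop}\label{prop:vanish}
Let $n\ge1$ and $v_i\in\mathcal V_{k_i}$. If $\sum k_i<2g-2+n$, then
\[
\int_{\Mb_{g,n}}L(c)L(d)L(s)\,K\Big[\frac1{s-\psi}\Big]\prod_{i=1}^nv_i(\psi_i)=0.
\]
\end{prop}

\subsection{Sums over stable graphs}

\subsubsection{}
Suppose we are given a finite set of colors $\alpha$, series $Y_\alpha(\psi)$, and series $E_{\alpha\alpha'}(\psi,\psi')=E_{\alpha'\alpha}(\psi',\psi)$. Define
\[
G_{g,n}[Y,E]=\sum_\Gamma\frac1{|\operatorname{Aut}\Gamma|}\,\iota_{\Gamma*}\Big(\prod_{\text{vertices}}K[Y_\alpha]\prod_{\text{edges}}E_{\alpha\alpha'}(\psi,\psi')\Big),
\]
where $\Gamma$ runs over stable graphs with colored vertices. When $n>0$ we use only one color.

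Suppose $E=E^0+E^1$, with $E^0$ diagonal in the colors. We may then sum over the $E^0$ edges first. The result is a sum over graphs with edges $E^1$ and vertices $G[Y_\alpha,E^0_{\alpha\alpha}]$. We call this \emph{resumming} $E^0$.

\subsubsection{}
For a scalar or matrix series $\rho$ with $\rho(\psi)\rho(-\psi)^t=1$, put
\[
E_\rho=\frac{1-\rho(\psi)\rho(\psi')^t}{\psi+\psi'}.
\]
Let $\rho_w(\psi)=\exp\sum_{k\geq1}(2k-2)!\,\beta_k(\psi/w)^{2k-1}$ be the Stirling series. For $\rho=\prod_j\rho_{w_j}$, the standard exponentiated form of \eqref{eq:mumford} is $\prod_jL(w_j)=G_{g,n}[\rho,E_\rho]\prod_i\rho(\psi_i)$ \cite{FP,Giv}. The class $K$ is multiplicative both in $Y$ and on boundary strata. Hence
\begin{equation}\label{eq:resum}
G_{g,n}[Y,E_\rho]=\prod_jL(w_j)\cdot K[Y/\rho]\prod_{i=1}^n\rho(\psi_i)^{-1}.
\end{equation}
For any matrix series $\rho$ as above, resumming $E_{\rho_w}$ now gives
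\begin{equation}\label{eq:twist}
G_{g,0}[\rho_wY,E_{\rho_w\rho}]=L(w)\,G_{g,0}[Y,E_\rho].
\end{equation}

\subsubsection{}
We also need to vary $Y$. Let $f(\psi)$ be a series with $f(0)=0$, and let $\Xi$ be a product of Hodge classes and series in $\psi_1,\dots,\psi_n$. As a formal series in $f$,
\begin{equation}\label{eq:shift}
\int_{\Mb_{g,n}}\Xi\,K[Y+f/\psi]=\sum_{m\ge0}\frac{(-1)^m}{m!}\int_{\Mb_{g,n+m}}\Xi\,K[Y]\prod_{j=1}^mf(\psi_{n+j}).
\end{equation}
To see this, let $\pi$ forget the last point of $\Mb_{g,n+1}$. There $K[Y]=\pi^*K[Y]/Y(\psi_{n+1})$. The derivative of $K[Y]$ in the direction $f/\psi$ is thus $-\pi_*(K[Y]f(\psi_{n+1}))$. Now iterate, using $\psi_i\psi_{n+1}=\pi^*\psi_i\cdot\psi_{n+1}$.

\subsection{Logarithmic potentials}

\subsubsection{}
Let $W$ be a linear combination of logarithms $\log(z-z_0)$. We assume that $\dd W$ has poles at $0$ and $\infty$, and that its zeros $z_\alpha$ are simple. Near $z_\alpha$ write $W=W(z_\alpha)+\xi^2/2$. For a germ $f=\sum_{j\ge-1}f_j\xi^j$, define
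\[
\widehat f_\alpha(\psi)=\sum_{k\ge-1}(2k+1)!!\,f_{2k+1}\psi^k,\qquad (-1)!!=1.
\]
For holomorphic $f$, this is the formal Laplace integral $(2\pi\psi)^{-1/2}\int e^{-\xi^2/2\psi}\,\dd f$, and $\widehat{\partial_Wf}=\widehat f/\psi$.

Let $E^W_{\alpha\alpha'}$ be the transform in both variables of $\log(z-z')$ if $\alpha\ne\alpha'$, and of $\log\frac{z-z'}{\xi-\xi'}$ if $\alpha=\alpha'$. With $\gamma_\alpha=(\dd z/\dd\xi)(z_\alpha)=W''(z_\alpha)^{-1/2}$, put
\[
\mathsf e_\alpha=\frac{\gamma_\alpha}{z-z_\alpha},\qquad y_\alpha=\frac{\gamma_\alpha}{z_\alpha},\qquad
\rho^W_{\alpha\alpha'}=\psi\,(\widehat{\mathsf e_{\alpha'}})_\alpha=\delta_{\alpha\alpha'}+O(\psi).
\]
The first identity below is a case of Eynard's factorization formula \cite{Eyn}.

\begin{lem}\label{lem:factor}
We have $E^W=E_{\rho^W}$ and $\widehat{\log z}=\rho^Wy$.
\end{lem}

\begin{proof}
The function $1/W'$ is the sum of a polynomial of degree one and $\sum\gamma_\alpha\mathsf e_\alpha$. Applying the sum of the operators $\partial_W$ in the two variables to $\log(z-z')$ therefore gives a constant minus $\sum\mathsf e_\alpha(z)\mathsf e_\alpha(z')$. Applying it to $\log(\xi-\xi')$ gives $-1/\xi\xi'$. Taking transforms proves the first identity. For the second, transform $\partial_W\log z=\text{const}+\sum y_\alpha\mathsf e_\alpha$.
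\end{proof}

\subsubsection{}
The basic example has a single critical point.

\begin{lem}\label{lem:beta}
Let $W=-A\log\zeta-B\log(\zeta-T)$ and $C=-A-B$. Then $\rho^W=\rho_A\rho_B\rho_C$. There is a constant $N\ne0$, independent of $k$ and $T$, such that
\[
\frac{\widehat{\zeta^k}}{\rho^W}=NkT^k\,\frac{\prod_{j=0}^{k-1}(A+j\psi)}{\prod_{j=1}^k(j\psi-C)},\qquad k\geq 1.
\]
In particular, if $C=s$, this series lies in $T^k\mathcal V_k$.
\end{lem}

\begin{proof}
Rescale to $T=1$ and let $N=\widehat{\log\zeta}\,(0)$. After division by $N$ all coefficients are rational in $A,B$, so we may take $A,B>0$. Up to a common elementary factor, $\widehat f$ is then the asymptotic expansion of $\int_0^1\zeta^{A/\psi}(1-\zeta)^{B/\psi}\dd f$. For $f=\log\zeta$, this integral is
\[
\frac{\Gamma(A/\psi)\,\Gamma(B/\psi+1)}{\Gamma((A+B)/\psi+1)}.
\]
Stirling's formula and Lemma \ref{lem:factor} give the first claim. The functional equation of $\Gamma$ gives the second. The numerator there has degree $k-1$ in $\psi$, so the last claim follows by partial fractions.
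\end{proof}

\subsection{The vanishing theorem}

\begin{proof}[Proof of Proposition \ref{prop:vanish}]
Take $W=-c\log\zeta-d\log(\zeta-T)$. Let $\omega_{g,n}$ be the Eynard--Orantin differentials of the curve $(x,y)=(W,\zeta)$ on $\PP^1$. For $2g-2+n>0$, they have poles only at the critical point $\zeta_*=cT/(c+d)$. By the theorem of Eynard and of Dunin-Barkowski, Orantin, Shadrin, and Spitz \cite{Eyn,DOSS},
\begin{equation}\label{eq:DOSS}
\operatorname*{Res}_{\zeta_1=\zeta_*}\cdots\operatorname*{Res}_{\zeta_n=\zeta_*}\;\omega_{g,n}\prod_i\zeta_i^{k_i}
=\pm\int_{\Mb_{g,n}}G_{g,n}[\widehat\zeta,E^W]\prod_i\widehat{\zeta^{k_i}}(\psi_i).
\end{equation}

There is also a closed formula for $\omega_{g,n}$. Put $S(x)=2\sinh(x/2)/x$ and
\[
\widetilde W=-c\,S(\hbar\partial_\zeta/c)^{-1}\log\zeta-d\,S(\hbar\partial_\zeta/d)^{-1}\log(\zeta-T).
\]
With square brackets now denoting coefficient extraction, \cite[Proposition 3.1]{ABDKS} states that
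\begin{multline*}
\omega_{g,n}=-[\hbar^{2g-2+n}]\prod_{i=1}^n\Big(\sum_{r\ge0}\Big(\dd_i\frac1{\dd W(\zeta_i)}\Big)^r[u_i^r]\Big)
\exp\Big(-\sum_iu_i\big(S(u_i\hbar\partial_{\zeta_i})\widetilde W(\zeta_i)-W(\zeta_i)\big)\Big)\\
\times\sum_{n\text{-cycles }\pi}\ \prod_{i=1}^n\frac{\dd\zeta_i}{\zeta_i-\zeta_{\pi(i)}+\hbar(u_i+u_{\pi(i)})/2}.
\end{multline*}
This is a finite sum of rational differentials. Their denominators are products of $\zeta_i$, $\zeta_i-T$, $\zeta_i-\zeta_*$, and $\zeta_i-\zeta_j$. For small $T$, the left side of \eqref{eq:DOSS} is an integral over the fixed torus $|\zeta_1|=1,\dots,|\zeta_n|=n$, on which none of these vanishes. It is therefore holomorphic at $T=0$.

Put $v^{(k)}=T^{-k}\widehat{\zeta^k}/\rho^W$. By Lemma \ref{lem:beta} this is an element of $\mathcal V_k$ independent of $T$, with a pole at $\psi=s/k$. Hence $v^{(1)},\dots,v^{(k)}$ is a basis of $\mathcal V_k$. By \eqref{eq:resum}, the right side of \eqref{eq:DOSS} is a nonzero constant times $T^{\sum k_i-(2g-2+n)}$ times the integral in the proposition, with $v_i=v^{(k_i)}$. That integral must vanish when the exponent is negative. The general case follows by multilinearity.
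\end{proof}

\section{Reduction along the conifold}\label{s:conifold}

We return to $Z=X\times\CC^2$ with the weights \eqref{eq:weights}, so that $s=a+b$. This section is devoted to the following result.

\begin{thm}\label{thm:flop}
For $g\geq2$, the function $H_g$ is flop invariant.
\end{thm}

Let $F_g(Q)=\sum_{m\ge0}\mathrm{GW}_{g,m}(Z)Q^m$ be the equivariant Gromov--Witten potential. By localization, $F_g(0)=H_g(\mathbf w_1)+H_g(\mathbf w_2)$. We will continue $F_g$ to $Q=\infty$, where the flopped geometry appears, and compare the two values by the residue theorem.

\subsection{A mirror description}

We use the logarithmic potential
\[
W=-p\log z+a\log(z-Q)+b\log(z-1),
\]
which has two critical points. Mirrors of this type appear in \cite{BCRR}, and the comparison below follows the method of \cite{DOSS,FLZ}.

\begin{lem}\label{lem:mirror}
The series $F_g$ is the expansion at $Q=0$ of
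\begin{equation}\label{eq:mirror}
(abcd)^{g-1}\int_{\Mb_g}L(a)L(b)L(c)L(d)\,G_{g,0}\big[\widehat{\log z},E^W\big].
\end{equation}
\end{lem}

\begin{proof}
Let $\sigma$ be the equivariant hyperplane class with restrictions $a-p$ and $0$ to the two fixed points. The small quantum cohomology of $Z$ has basis $1,\sigma$, with the standard toric relation
\begin{equation}\label{eq:QH}
\sigma*(\sigma+p-a)=Q\,(a-\sigma)*(s-p-\sigma).
\end{equation}
Write vectors in the basis of normalized idempotents. Let $\sigma_\alpha$ be the eigenvalues of $\sigma*$, and choose $u_\alpha$ with $Q\partial_Qu_\alpha=\sigma_\alpha$.

Givental's formula \cite{Giv}, in the form allowing noncompact toric targets \cite{Zong}, states that $F_g=\int G_{g,0}[\rho\cdot1,E_\rho]$. Here $\rho=1+O(\psi)$ is the inverse of the $R$-matrix. It is a power series in $Q$ with two properties.
\begin{enumerate}
\item For $v=1,\sigma$, the vector $\Phi(v)_\alpha=e^{-u_\alpha/\psi}(\rho v)_\alpha$ satisfies $-\psi Q\partial_Q\Phi(v)=\Phi(\sigma*v)$.
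\item At $Q=0$, the matrix $\rho$ is diagonal with entries $\prod_{w\in\mathbf w_\alpha}\rho_w$.
\end{enumerate}
These properties determine $\rho$. Indeed, the ratio $M$ of two solutions satisfies $\psi Q\partial_QM=[\operatorname{diag}(\sigma_\alpha),M]$, so it is diagonal and constant. We will show that $\rho=\rho_a\rho_b\rho_c\rho_d\,\rho^W$.

Consider the function $\sigma(z)=Q\partial_QW=-aQ/(z-Q)$. At a critical point,
\[
a-\sigma=\frac{az}{z-Q},\qquad \sigma+p-a=\frac{bz}{z-1},\qquad s-p-\sigma=-\frac b{z-1}.
\]
So its values $\sigma(z_\alpha)$ are the roots $\sigma_\alpha$ of \eqref{eq:QH}, and we may take $u_\alpha=W(z_\alpha)$. The residue theorem for $\sigma^j\,\dd z/(z^2W')$, compared with localization on $Z$, gives
\[
\sum_\alpha y_\alpha^2=\frac1p+\frac1{s-p}=abcd\int_Z1,\qquad
\sum_\alpha\sigma_\alpha y_\alpha^2=\frac ap=abcd\int_Z\sigma .
\]
The unit therefore has coordinates $y_\alpha/\sqrt{abcd}$.

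Now put
\[
f_0=\frac1{zW'},\qquad f_1=\sigma f_0,\qquad f_2=\sigma^2f_0+\sigma.
\]
Since $zW'=-\sigma+O(1)$ near $z=Q$, these rational functions have poles only at the $z_\alpha$. Thus $f_j=\text{const}+\sum\sigma_\alpha^jy_\alpha\mathsf e_\alpha$, and $\psi\widehat f_j$ is $\rho^W$ applied to the vector $(\sigma_\alpha^jy_\alpha)_\alpha$. The functions $\eta_0=\log z$ and $\eta_1=-a\log(1-Q/z)$ satisfy
\[
\partial_W\eta_j=f_j,\qquad (Q\partial_Q-\sigma\partial_W)\eta_j=-f_{j+1}.
\]
The last operator is differentiation at fixed $W$, so it commutes with $\eta\mapsto e^{-u_\alpha/\psi}\widehat\eta_\alpha$. Since $\widehat\eta_j=\psi\widehat f_j$, this proves (1) for $\rho^W$.

As $Q\to0$, use the coordinate $z/Q$ near the first critical point and $z$ near the second. In these coordinates $\dd W$ and the $\mathsf e_\alpha$ depend holomorphically on $Q$. At $Q=0$, each $\mathsf e_\alpha$ is constant near the other critical point. The limiting potentials are those of Lemma \ref{lem:beta}, with
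\[
(A,B,C)=(p,-a,a-p)\quad\text{and}\quad(p-a,-b,s-p).
\]
Since $\rho_w\rho_{-w}=1$, property (2) holds for $\rho_a\rho_b\rho_c\rho_d\,\rho^W$. The lemma now follows from \eqref{eq:twist} and Lemma \ref{lem:factor}.
\end{proof}

\begin{lem}\label{lem:rational}
The series $F_g$ is a rational function of $Q$, regular on $\PP^1\setminus\{1\}$. Its value at $\infty$ is obtained from $F_g(0)$ by exchanging $a$ and $b$.
\end{lem}

\begin{proof}
The expression \eqref{eq:mirror} is rational in $Q$, $z_\alpha$, and $\gamma_\alpha$. It does not depend on the order of the critical points or on the signs of the $\gamma_\alpha$, so it is rational in $Q$. The substitution $z\mapsto Qz$ shows that it is invariant under $(Q,a,b)\mapsto(Q^{-1},b,a)$. This proves the last assertion, and shows that $F_g$ is regular at $\infty$ as well as at $0$. Apart from $Q=1$, poles can occur only at roots of the discriminant $\Delta(Q)$ of
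\begin{equation}\label{eq:crit}
z(z-Q)(z-1)W'=-p(z-Q)(z-1)+az(z-1)+bz(z-Q).
\end{equation}

To exclude these poles, we vary the weights. For $m>0$ the space $\Mb_g(X,m)$ is proper, of virtual dimension zero. Hence $cd\cdot\mathrm{GW}_{g,m}(Z)$ is a homogeneous polynomial of degree $2g$ in the weights. As the weights vary, $F_g$ thus stays in a fixed finite-dimensional space of power series. The rational functions in that space have their poles in a fixed finite set $\Sigma$.

For each fixed $Q_0\ne1$, the value $\Delta(Q_0)$ is a nonzero polynomial in $p,a,b$, because it equals $p^2(1-Q_0)^2$ at $a=b=0$. For general weights, therefore, no root of $\Delta$ lies in $\Sigma\setminus\{1\}$.
\end{proof}

\subsection{The gap}

It remains to study $Q=1$. Here the Calabi--Yau condition enters, through Proposition \ref{prop:vanish}.

\begin{lem}\label{lem:gap}
Let $T=\log Q$. There is a constant $c_g$ such that $F_g=c_gT^{2-2g}+O(1)$ as $T\to0$.
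\end{lem}

\begin{proof}
By \eqref{eq:crit}, one critical point tends to $z=1$ and the other to $p/(p-s)$. We give them colors $1$ and $2$, and write $Y=\widehat{\log z}$. The series $Y_2$ and $E^W_{22}$ are holomorphic at $T=0$, and $Y_2(0)$ does not vanish there.

\emph{A normal form.} We claim that there is a coordinate $\zeta$ near $z=1$, holomorphic in $(z,T)$, such that
\begin{equation}\label{eq:normal}
\dd W=\dd\big(b\log\zeta+a\log(\zeta-T)\big),\qquad \zeta(1)=0,\qquad\zeta(Q)=T.
\end{equation}
We use Moser's method. Put $w=z-1$, $t=Q-1$, and $h=-p\log(1+w)$. For $0\le\mu\le1$, let
\[
W_\mu=b\log w+a\log(w-t)+\mu h.
\]
The holomorphic function $w(w-t)\partial_wW_\mu$ equals $sw+O(w^2)$ at $t=0$. Weierstrass division gives
\[
h=-k(w,t,\mu)\,w(w-t)\,\partial_wW_\mu+r(t,\mu)
\]
with $k,r$ holomorphic. The vector field $k\,w(w-t)\partial_w$ vanishes on $w=0$ and $w=t$. Its flow thus exists near the origin up to time $\mu=1$, fixes these two points, and pulls $\dd W_1$ back to $\dd W_0$. Rescaling the resulting coordinate by the unit $T/t$ proves the claim.

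\emph{Admissible series.} The potential \eqref{eq:normal} is that of Lemma \ref{lem:beta}, with $(A,B,C)=(-b,-a,s)$. Put $\rho=\rho_{-a}\rho_{-b}\rho_s$. Call a series $\sum_{k\ge1}T^kv_k(\psi)$ \emph{admissible} if $v_k\in\mathcal V_k$ for all $k$. Admissible series form a module over $\CC[[T]]$. By Lemma \ref{lem:beta} and Taylor expansion, $\widehat f/\rho$ is admissible for every function $f(\zeta,T)$ holomorphic near the origin.

The function $\log z-\zeta$ vanishes on $\zeta=0$ and on $\zeta=T$. Hence $(\log z-\zeta)\,\dd W=\dd f$ for a holomorphic function $f$, which we may take to vanish to second order at the origin. It follows that
\begin{equation}\label{eq:Y}
\frac{Y_1}\rho=\frac{N'T}{s-\psi}+\frac1\psi\cdot\frac{\widehat f}\rho ,
\end{equation}
where $N'$ is a nonzero constant. The series $\widehat f/\rho$ is admissible, is $O(T^2)$, and vanishes at $\psi=0$.

For the edges, write $E^W_{11}=E_\rho+E^1$. Here $E^1$ is the transform of $\log\frac{z-z'}{\zeta-\zeta'}$, which is holomorphic in $(\zeta,\zeta',T)$. Thus $E^1/\rho(\psi)\rho(\psi')$ is a $T$-adically convergent sum of products of two admissible series. In the same way, each coefficient in $\psi'$ of $E^W_{12}/\rho(\psi)$ is admissible.

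\emph{The graph sum.} Resum $E_\rho$ in \eqref{eq:mirror}, and restrict the four Hodge factors to the vertices. By \eqref{eq:resum}, a vertex of color $1$ now carries a factor $\rho^{-1}$ on each half-edge, together with the class
\[
L(a)L(b)L(c)L(d)\cdot L(-a)L(-b)L(s)\,K[Y_1/\rho]=L(c)L(d)L(s)\,K[Y_1/\rho].
\]
Expand $K[Y_1/\rho]$ using \eqref{eq:Y} and \eqref{eq:shift}. The expansion converges $T$-adically because $\widehat f=O(T^2)$. A vertex of color $1$ and genus $g'$ then contributes a sum of constant multiples of
\[
T^{-(2g'-2+n)}\int_{\Mb_{g',n}}L(c)L(d)L(s)\,K\Big[\frac1{s-\psi}\Big]\prod_{i=1}^nv_i(\psi_i),
\]
with every $v_i$ admissible. If $n\ge1$, Proposition \ref{prop:vanish} shows that no negative power of $T$ occurs. The case $n=0$ arises only from the graph with no edges and the term $m=0$ of \eqref{eq:shift}. That term is a constant times $T^{2-2g}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flop}]
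By Lemma \ref{lem:rational}, the differential $F_g\,\dd Q/Q$ has poles only at $0$, $1$, and $\infty$. Near $Q=1$ it is $F_g\,\dd T$, which has no residue by Lemma \ref{lem:gap}. Hence $F_g(0)=F_g(\infty)$, and this is \eqref{eq:flop}.
\end{proof}

\section{Rigidity}\label{s:rigid}

We have now checked both properties of the Hodge integrals. In this section we show that they leave no further freedom. The final step uses the antipode of the shuffle algebra, as in parity arguments for multiple zeta values \cite{IKZ}.

\begin{thm}\label{thm:rigid}
Let $D$ be a symmetric rational function on $V$, regular away from the hyperplanes $\ep_i=0$, with $D(-\ep)=D(\ep)$. Suppose that $D$ is flop invariant and vanishes to order at least two along each divisor $\ep_i+\ep_j=0$. Then $D=0$.
\end{thm}

\begin{proof}
\emph{The coordinate hyperplanes.} Let $p\to0$ in \eqref{eq:flop}. The first two entries of $\mathbf w_2$ sum to $p$, so $D(\mathbf w_2)=O(p^2)$, and likewise after the flop. Therefore
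\[
D(p,a-p,b,c,d)-D(p,a,b-p,c,d)=O(p^2).
\]
Suppose that $D\neq0$ has order $m\le0$ along $\ep_1=0$, and write $D=\ep_1^mR$. The left side is
\[
p^{m+1}\big((\partial_3-\partial_2)R\big)(0,a,b,c,d)+O(p^{m+2}).
\]
So $\partial_3-\partial_2$ kills $R|_{\ep_1=0}$, and by symmetry this restriction is constant. It vanishes where $\ep_2+\ep_3=0$, so it is zero, contrary to the choice of $m$. Thus $D$ is a polynomial that vanishes on every hyperplane $\ep_i=0$.

\emph{A four-term identity.} For $a+b+c+d=0$, put $D_a(p)=D(p,a-p,b,c,d)$. Define $D_b,D_c,D_d$ by permuting the letters. Flop invariance says that
\[
D_a(p)+D_b(p-a)=D_b(p)+D_a(p-b).
\]
Consequently
\[
\Pi(p;a,b,c,d)=D_a(p)+D_b(p-a)+D_c(p-a-b)+D_d(p-a-b-c)
\]
is invariant under adjacent transpositions, and so is symmetric in $a,b,c,d$. By inspection, $\Pi(p;a,b,c,d)=\Pi(p-a;b,c,d,a)$. The polynomial $\Pi$ is therefore periodic in $p$, and hence independent of $p$. At $p=0$, the first and last terms have an argument equal to zero, and each middle term has two opposite arguments. We conclude that $\Pi=0$.

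\emph{Shuffles.} Define a linear functional on words in four distinct letters by
\[
\langle t_1t_2t_3t_4\rangle=D(-t_1,\,t_1-t_2,\,t_2-t_3,\,t_3-t_4,\,t_4),
\]
and let $\sh$ denote the shuffle product. Then
\[
\langle t\sh t_1t_2t_3\rangle=\Pi(-t;\,-t_1,\,t_1-t_2,\,t_2-t_3,\,t_3)=0.
\]
Since $D$ is even and symmetric, reversing a word does not change its value. The antipode identity
\[
t_1t_2t_3t_4-t_1\sh t_2t_3t_4+t_2t_1\sh t_3t_4-t_3t_2t_1\sh t_4+t_4t_3t_2t_1=0
\]
thus gives $2\langle t_1t_2t_3t_4\rangle=-\langle t_2t_1\sh t_3t_4\rangle$. Add the same equation with $t_1$ and $t_2$ exchanged. The right side becomes $-\langle t_1\sh(t_2\sh t_3t_4)\rangle=0$, so $\langle t_1t_2t_3t_4\rangle=-\langle t_2t_1t_3t_4\rangle$.

Suppress the last two arguments of $D$, and put $s=x+y+w$. The last equation reads
\[
D(x,y,w)=-D(s-w,\,-y,\,s-x).
\]
Applying it again, with $s-w$ as the middle argument, gives $D(x,y,w)=D(x,y+s,w-s)$. A polynomial with this periodicity is killed by $\partial_2-\partial_3$. By symmetry $D$ is constant on $V$, and so $D=0$.
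\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The function $D=H_g-r_gI_g$ is symmetric and homogeneous of even degree $2g-2$, with poles only along the hyperplanes $\ep_i=0$. It is flop invariant by Lemma \ref{lem:Iflop} and Theorem \ref{thm:flop}. Proposition \ref{prop:first} supplies the remaining hypothesis of Theorem \ref{thm:rigid}, so $D=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:global}]
Let the $\ep_i$ be the equivariant Chern roots of $\mathrm T_Z$, whose sum is zero. The constant maps form $\Mb_g\times Z$, with obstruction bundle the dual Hodge bundle tensored with $\mathrm T_Z$. The invariant is therefore $\int_Ze_5H_g$. On the other hand, $e_5I=\ch(\mathrm T_Z-\Omega^1_Z)\operatorname{td}(Z)$. The claim follows from Theorem \ref{thm:main} and equivariant Riemann--Roch, with both sides defined by localization.
\end{proof}

\end{document}
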